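# Automorphic forms as sums of Borcherds products

Claude

*Autonomous unpublished manuscript*

2020 MSC: 11F55, 14G35

## 1. Introduction

The moduli space of marked cubic surfaces is a quotient of the complex 4-ball. Allcock and Freitag [AF] embedded its Baily–Borel compactification in $P^9$ by means of 270 automorphic forms whose zeros lie on mirrors, and Kondō [Ko] treated Enriques surfaces in a similar spirit. These constructions depend on special features of the lattices involved. In this paper we show that the underlying phenomenon is general: on almost every ball quotient defined by a Hermitian lattice over an imaginary quadratic order, the Borcherds products span the automorphic forms.

In the following statement $L$ is the underlying even $\mathbb Z$-lattice and $L'$ is its dual. The discriminant kernel consists of the isometries that preserve the symmetric domain and act trivially on $L'/L$.

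**1.1 Theorem.** *For every $n$ there are positive integers $d(n)$ and $w(n)$ with the following property. Let $\Gamma$ be the discriminant kernel of either*

(a) *an integral Hermitian lattice of signature $(n,1)$, $n\ge2$, over an order in an imaginary quadratic field, or*

(b) *an even lattice of signature $(n,2)$, $n\ge3$, whose bilinear form is divisible by some prime,*

*and suppose $|L'/L|\ge d(n)$. If $\Gamma$ has one Borcherds product of weight $k$ and character $\chi$, then every automorphic form for $\Gamma$ of weight $k$ and character $\chi$ is a finite linear combination of such products. There is such a product whenever $\chi=1$ and $w(n)$ divides $k$.*

The products are meromorphic, and their poles cancel in the sum. They belong to the same group as the given form. The bound on $|L'/L|$ excludes only finitely many lattices in each dimension, even if the field is allowed to vary.

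We also obtain projective models. For the groups of the theorem, holomorphic products define a finite birational morphism from the Baily–Borel compactification, which is an embedding away from finitely many Heegner divisors. Without the divisibility in (b), the products still generate the function field. This covers the moduli spaces of polarized K3 surfaces of large degree.

The multiplicative structure of Borcherds products has been studied closely. Bruinier proved converse theorems [Br1] and constructed products with prescribed zeros [Br2]. See [Ho] and [Ya] for unitary groups, and [Ma2] for products on special subvarieties. The results on their additive span that we know of concern individual groups, as in [AF], or come from computations with paramodular forms [GPY], [PSY]. For modular curves, the analogous question about eta quotients was posed by Ono and studied by Rouse and Webb [RW].

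The main difficulty is to separate two points which lie on no Heegner divisor, since the divisor of a product says nothing about its values there. We first work with one unimodular lattice of large rank. There we show, by projective geometry, that the products can fail to separate points only along curves and along certain special subvarieties. We then embed the given lattice so as to avoid all of these. Enlarging the lattice is a device of Borcherds [Bo1], developed by Howard and Madapusi Pera [HM]. The freedom we need in choosing the embedding comes from an equidistribution theorem of Einsiedler, Margulis, Mohammadi and Venkatesh [EMMV].

Our constant $d(n)$ is not effective, so we do not recover the explicit results of [AF]. We do not know whether the bound on $|L'/L|$, or the divisibility in (b), can be dropped.

## 2. Borcherds products

Let $L$ be an even lattice of signature $(b,2)$ with $b\ge3$, and put $Q(x)=(x,x)/2$. Our sign convention is opposite to that of [AF]. We write $D_L$ for one component of
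$$\{[z]\in P(L_{\mathbb C}) : (z,z)=0,\ (z,\bar z)<0\},$$
and $\Gamma_L$ for the group of isometries that preserve $D_L$ and act trivially on $L'/L$.

We treat two cases together.

- In the *orthogonal case* we put $D=D_L$ and $\Gamma=\Gamma_L$.
- In the *Hermitian case*, $L$ underlies an integral Hermitian lattice of signature $(n,1)$, $n\geq 2$, over an imaginary quadratic order $\mathfrak o$. Here $(x,y)=\langle x,y\rangle+\langle y,x\rangle$ and $b=2n$. Let $\delta\in\mathfrak o$ be a square root of the discriminant of $\mathfrak o$. The negative lines in one eigenspace of $\delta$ form an $n$-ball $D$, and we choose $D_L$ to contain it. The group $\Gamma$ consists of the elements of $\Gamma_L$ commuting with $\delta$.

We write $X=D/\Gamma$, and $\overline X$ for its Baily–Borel compactification [BB]. The boundary has codimension at least 2. An automorphic form of weight $k$ and character $\chi$ is a holomorphic function $G$ on the cone over $D$ with $G(tz)=t^{-k}G(z)$ and $G(\gamma z)=\chi(\gamma)G(z)$.

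If $x\in L'$ and $Q(x)>0$, the image of $x^\perp\cap D$ in $X$ is called a *Heegner divisor*. The *special lattice* of $z\in D$ is $\{x\in L:(x,z)=0\}$, which is positive definite. We call $z$ *non-special* if this lattice is zero, that is, if $z$ lies on no Heegner divisor.

We recall Borcherds' construction ([Bo1], Theorem 13.3). Let $f$ be a weakly holomorphic modular form of weight $1-b/2$ for the Weil representation on $\mathbb C[L'/L]$. Suppose that its coefficients $c(m,\mu)$ are integers for $m\le0$, and that $c(0,0)$ is even. Then there is a meromorphic automorphic form $\Psi_f$ on $D_L$, for $\Gamma_L$ and a character of finite order, with weight $c(0,0)/2$ and divisor
$$\tfrac12\sum_{x\in L',\ Q(x)>0}c(-Q(x),x)\,x^\perp .$$

By a *Borcherds product*, or just a *product*, we mean a nonzero constant multiple of the restriction of some $\Psi_f$ to $D$. The restriction makes sense because no nonzero real vector is orthogonal to all of $D$. The products form a multiplicative group. A product of weight 0 and trivial character will be called a *unit*.

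A principal part with $c(-m,\mu)=c(-m,-\mu)$ occurs for some $f$ if and only if
$$\sum_{m>0,\ \mu}c(-m,\mu)\,a(m,\mu)=0\tag{2.1}$$
whenever the $a(m,\mu)$ are the coefficients of a cusp form of weight $1+b/2$ for the dual representation [Bo2]. Such cusp forms satisfy $a(m,\mu)=a(m,-\mu)$. All these spaces have bases with integral coefficients ([Mc]; see also [Br2]). So every rational solution of (2.1) has a multiple which gives a product with trivial character.

The next lemma is a variant of results in [Br2].

**2.1 Lemma.** *Let $x\in L'$ with $Q(x)>0$. There is a holomorphic product, of positive weight and trivial character, that vanishes on $x^\perp$ and has all its zeros on hyperplanes $y^\perp$ with $y\equiv x$ mod $L$.*

*Proof.* Let $\mu$ be the class of $x$. Let $\ell_m$ be the functional $g\mapsto a(m,\mu)$ on the space of cusp forms with real coefficients. We claim that the convex cone generated by the $\ell_m$ is a linear subspace.

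If not, some cusp form $g$ has $a(m,\mu)\ge0$ for all $m$, and not always zero. Its component $g_\mu(it)$ is then positive and increases as $t$ decreases to 0. But $g_\mu$ is a cusp form for a congruence subgroup, so $g_\mu(it)\to0$. This proves the claim.

Hence there is a finite relation $\sum c_m\ell_m=0$ with $c_m\ge0$ and $c_{Q(x)}>0$, and we may take the $c_m$ rational. We apply (2.1) with $c(-m,\pm\mu)=c_m$ and all other coefficients of the principal part zero. The resulting product is holomorphic and nonconstant, so its weight is positive. ∎

We say that $L$ is *divisible* if we are in the Hermitian case, or if all inner products in $L$ are divisible by a prime $p$. In the latter case we put $\delta=p$. In both cases
$$L\subseteq\delta L'.\tag{2.2}$$
In the Hermitian case this holds because $\delta^{-1}\mathfrak o$ is the dual of $\mathfrak o$ under the trace.

**2.2 Proposition.** *Every point of $\overline X$, other than a non-special point of $X$, is a zero of some holomorphic product with trivial character. If $L$ is divisible, these products have no common zero in $\overline X$.*

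*Proof.* A boundary point is attached to an isotropic sublattice $I$ of $L$, which is stable under $\delta$ in the Hermitian case. There is a vector $x\in I^\perp$ with $Q(x)>0$, and the closure of its Heegner divisor contains the boundary point. So the first claim follows from Lemma 2.1.

Now suppose $L$ is divisible, and fix a point of $\overline X$. If it is represented by $z\in D$, put $N=z^\perp\cap L'$. If it is a boundary point, put $N=I^\perp\cap L'$. In either case $L'/N$ is a nonzero free abelian group, on which $\delta$ acts with determinant of absolute value greater than 1. Hence $N+\delta L'\ne L'$, and by (2.2) there is $x\in L'$ outside $N+L$. Adding a vector of $L$, we may assume $Q(x)>0$. Let $\Psi$ be the product given by Lemma 2.1. In the first case it is clear that $\Psi(z)\neq0$.

Suppose $\Psi$ vanishes at the boundary point. Since the boundary has codimension at least 2, that point is a limit of zeros of $\Psi$ in $X$. For $z\in D$ let $\|\cdot\|_z$ be the positive definite majorant of the bilinear form. By the definition of the topology of $\overline X$, the zeros have representatives $z_j$ with $\|e\|_{z_j}\to0$ for every $e\in I$. Each $z_j$ is orthogonal to some $y_j\equiv x$ mod $L$, and $\|y_j\|_{z_j}^2=2Q(y_j)$ is bounded. The Cauchy–Schwarz inequality shows that the integers $(y_j,e)$ tend to zero. Thus $y_j\in N$ for large $j$, contrary to the choice of $x$. ∎

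*Remark.* The second claim needs some hypothesis. If $L$ is unimodular and contains $E_8$, a point orthogonal to this $E_8$ lies on every Heegner divisor.

## 3. Sums of products

Everything in this section rests on the following theorem, which we prove in section 6. It does not assume divisibility.

**3.1 Theorem.** *For every $b\ge3$ there are positive integers $d$ and $w$ such that the following statements hold, in both cases, whenever $|L'/L|\ge d$.*

1. *No nontrivial element of $\Gamma$ fixes a non-special point of $D$.*
2. *There are finitely many units which separate any two non-special points of $X$, and whose differentials span the cotangent space at every non-special point.*
3. *There is a product of weight $w$ with trivial character.*

Let $R$ be the complex span of the units. It is a ring. Let $S$ be the ring of all quotients $G/\Phi$, where $\Phi$ is a holomorphic product, $G$ is an automorphic form of the same weight, and both have trivial character. By Lemma 2.1, the poles of any product can be cancelled by multiplying with a holomorphic product of trivial character. In particular $R\subseteq S$.

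**3.2 Theorem.** *If $L$ is divisible and $|L'/L|\ge d$, then $R=S$.*

*Proof.* By Proposition 2.2 we can choose holomorphic products $\Psi_0,\dots,\Psi_s$ with trivial character and no common zero in $\overline X$. Taking powers, we may assume that they are sections of one ample line bundle, of weight $k_0$. They define a finite morphism to $P^s$. Therefore the coordinate ring $A$ of the affine variety $\{\Psi_0\ne0\}\subset\overline X$ is a finite module over $\mathbb C[\Psi_1/\Psi_0,\dots,\Psi_s/\Psi_0]$, which is a subring of $R$.

The ring $S$ is obtained from $A$ by inverting the elements $\Phi^{k_0}/\Psi_0^{k}$, where $\Phi$ runs over the holomorphic products with trivial character and $k$ is the weight of $\Phi$. These elements are units, so their inverses lie in $R$. It follows that $S$ is a finite $R$-module.

Up to scalars we have inverted only countably many elements. An irreducible complex variety is not a countable union of proper subvarieties. So the maximal ideals of $S$ correspond to the closed points at which none of the inverted elements vanishes. By Proposition 2.2 these are exactly the non-special points of $X$.

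Let $\mathfrak n$ be a maximal ideal of $R$. Since $S$ is finite over $R$, the quotient $S/\mathfrak nS$ is a nonzero finite-dimensional algebra over $R/\mathfrak n$. Its maximal ideals are non-special points. In particular $R/\mathfrak n=\mathbb C$, and every unit takes the same value at all these points. By Theorem 3.1 there is only one such point, $X$ is smooth there, and $\mathfrak n$ spans the cotangent space. Hence $S/\mathfrak nS=\mathbb C$, that is, $S=R+\mathfrak nS$.

This holds for every $\mathfrak n$. Nakayama's lemma, applied to the finite $R$-module $S/R$, gives $R=S$. ∎

*Proof of Theorem 1.1.* Let $G$ be an automorphic form and $\Psi$ a product, both of weight $k$ and character $\chi$. Then $G/\Psi$ lies in $S$, so it is a finite sum of units $u_i$. Thus
$$G=\sum_i u_i\Psi,$$
and each $u_i\Psi$ is a product of weight $k$ and character $\chi$. The last assertion follows from part 3 of Theorem 3.1. For $d(n)$ and $w(n)$ we take the maximum of the numbers $d$, and the product of the numbers $w$, belonging to $b=2n$ and (if $n\geq3$) $b=n$. ∎

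**3.3 Corollary.** *For the groups of Theorem 1.1, there are holomorphic products of a common weight which define a finite birational morphism from $\overline X$ to a projective variety. It is an embedding outside the closures of finitely many Heegner divisors.*

*Proof.* We keep the notation of the proof of Theorem 3.2. The algebra $A$ has finitely many generators, and these are linear combinations of units $u_1,\dots,u_t$. Choose a holomorphic product $\Phi$, with trivial character and weight $ak_0$, such that $\Phi/\Psi_0$ and all the $u_i\Phi$ are holomorphic. We use the forms $\Psi_j^a$, $\Phi$ and $u_i\Phi$. They have no common zero, so they define a finite morphism. The coordinate ring of $\{\Phi\neq0\}$ is $A[\Psi_0^a/\Phi]$, and it is generated by the quotients of these forms by $\Phi$. ∎

**3.4 Corollary.** *If $|L'/L|\ge d$, the units generate the function field of $X$, whether or not $L$ is divisible.*

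*Proof.* The units of Theorem 3.1 define a rational map which is injective outside countably many divisors. It is therefore birational onto its image. ∎

Multiplying the form on $L$ by $N\ge2$ gives a divisible lattice $L(N)$ with the same domain. Its discriminant kernel acts trivially on $L/NL$. So Theorem 1.1 says something about every lattice: any form of weight divisible by $w(n)$, for any congruence subgroup and the trivial character, is a sum of products for a suitable $L(N)$. For the discriminant kernel of an even lattice with $|L'/L|\ge d(n)$, one can take $N=2$.

## 4. Hyperplane sections

Let $V$ be a complex vector space of dimension $\rho$ with a nondegenerate symmetric bilinear form, and let $B$ be a connected complex manifold. We call a holomorphic map $z:B\to V-\{0\}$ *full* if its image spans $V$ and the induced map to $P(V)$ has rank at least 2 somewhere. Our aim is to show that a full map is determined, up to a projective transformation, by its hyperplane sections.

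Fix a full map $z$. Let $\Omega$ be the set of pairs $(t,x)\in B\times V$ such that the function $(x,z)$ vanishes at $t$ and has nonzero differential there. It is the complement of a proper analytic subset in a vector bundle over $B$, so it is a connected manifold. The projection $\Omega\to V$ is a submersion. We write $\Sigma(t,x)$ for the germ at $t$ of the smooth hypersurface $(x,z)=0$.

If $u:B\to V$ is holomorphic, we put
$$N_u(t,x)=\{y\in V:(y,u)\text{ vanishes on }\Sigma(t,x)\}.$$
Near a point of $\Omega$, the hypersurfaces $\Sigma$ are graphs over a fixed polydisc, depending holomorphically on $x$. Then $N_u$ depends only on $x$. It is the common kernel of a sequence of linear forms that depend holomorphically on $x$, namely the Taylor coefficients of $(y,u)$ on these graphs. So each condition $\dim N_u\ge j$ defines a closed analytic subset of $\Omega$, and $N_u$ is a holomorphic vector bundle on the open set where its dimension is smallest.

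**4.1 Lemma.**

(a) *Outside a proper closed analytic subset of $\Omega$ we have $N_z(t,x)=\mathbb Cx$.*

(b) *Suppose $z'$ is also full and $N_{z'}\ne0$ everywhere on $\Omega$. Then there is $T\in GL(V)$ such that, for all $t$ and $x$, we have $(x,z(t))=0$ if and only if $(Tx,z'(t))=0$.*

*Proof.* Let $u$ be $z$ or $z'$. We work near a general point of $\Omega$, and write $\Sigma$ for the connected graph belonging to $x$.

Let $R_1$ be the space of restrictions to $\Sigma$ of the functions $(\xi,z)$, $\xi\in V$. Let $R_j$ be the span of the $j$-fold products of its elements, with $R_0=\mathbb C$. Since $z$ is full, $\dim R_j\ge\dim R_1\ge2$ for $j\ge1$.

The functions $(y,u)$, $y\in V$, form a space of dimension $\rho$, which we filter by the order of vanishing along $\Sigma$. Dividing by $(x,z)^i$ and restricting to $\Sigma$ identifies the $i$th graded piece with a space $G_i$ of functions on $\Sigma$. We have $\sum\dim G_i=\rho$.

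Let $y(x)$ be a nonzero holomorphic section of $N_u$. The function $(y(x),u(t))$ vanishes on $\Omega$ but not identically. After moving the base point slightly, we can write
$$(y(x),u(t))=g(t,x)\,(x,z(t))^e,\qquad e\ge1,\tag{4.1}$$
where $g$ has no zeros. We differentiate $j\le e$ times with respect to $x$, in directions $\xi_1,\dots,\xi_j$. The left side remains of the form $(y_1,u)$ with $y_1\in V$. The right side becomes a nonzero constant times
$$g\,(\xi_1,z)\cdots(\xi_j,z)\,(x,z)^{e-j},$$
plus terms of higher order along $\Sigma$. Therefore
$$gR_j\subseteq G_{e-j}\qquad(0\le j\le e).\tag{4.2}$$

To prove (a), take $u=z$. For any section $y$ of $N_z$, write $(y,z)=h\cdot(x,z)$. One differentiation gives $hR_1\subseteq R_1$ on $\Sigma$. Since $R_1$ has finite dimension, $h$ satisfies a polynomial equation on $\Sigma$. So it is constant there, say equal to $h(x)$. Every element of a fibre of $N_z$ extends to a section, so this shows that $G_1=\mathbb C$.

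If $N_z$ had rank at least 2, we could choose $y$ independent of $x$ and replace it by $y-h(x)x$. This section has $e\ge2$. Then (4.2) with $j=e-1$ would give $\dim G_1\ge2$, a contradiction. This proves (a), and shows that $\dim R_1=\rho-1$.

To prove (b), take $u=z'$. If $e\ge2$, then (4.2) gives $\rho\ge1+2(\rho-1)$, which is impossible. So $e=1$, $G_0=gR_1$, and $N_{z'}$ is the line spanned by $y(x)$. Differentiating (4.1) once gives
$$(\partial_\xi y,z')=g\,(\xi,z)\quad\text{on }\Sigma.$$
Hence the map $\varphi:[x]\mapsto[y(x)]$ is a local biholomorphism of $P(V)$.

We claim that $\varphi$ takes lines to lines. Choose a smooth curve in $\Sigma$ on which the functions in $R_1$ remain independent, and a point of it where their Wronskian is nonzero. Near this point, any $\rho-2$ distinct points of the curve impose independent conditions on $R_1$. Moreover, for all $\xi$ in a nonempty open subset of $V$, the function $(\xi,z)$ has $\rho-2$ distinct zeros $t_i$ there.

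For small $s$ the points $t_i$ lie on the hypersurface belonging to $x+s\xi$. So $y(x+s\xi)$ is orthogonal to all the $z'(t_i)$. These $\rho-2$ vectors are independent, because $G_0=gR_1$. Thus $y(x+s\xi)$ stays in a 2-dimensional subspace as $s$ varies. This is a polynomial condition on $\xi$, so it holds for all $\xi$, and the claim follows.

By the local form of the fundamental theorem of projective geometry (see [Sh]), $\varphi$ is induced by some $T\in GL(V)$. Then $(Tx,z'(t))$ vanishes on an open subset of $\Omega$, hence on all of $\Omega$. This gives (b). ∎

We will apply this with $V=M_{\mathbb C}$, where $M$ is a lattice of signature $(r,2)$ and $z$ takes values in the cone over $D_M$. Let $\Omega_{\mathbb R}$ be the set of $(t,x)\in\Omega$ with $x$ real.

**4.2 Lemma.** *The set $\Omega_{\mathbb R}$ is nonempty, its projection to $M_{\mathbb R}$ is an open map, and the pairs with $x$ rational are dense in it. No proper closed analytic subset of $\Omega$ contains a nonempty open subset of $\Omega_{\mathbb R}$.*

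*Proof.* Choose $t$ and a derivative $\dot z(t)$ that is not proportional to $z(t)$. It is orthogonal to $z(t)$, so it does not lie in the span of $z(t)$ and $\bar z(t)$. Hence some real $x$ is orthogonal to $z(t)$ but not to $\dot z(t)$, and $(t,x)\in\Omega_{\mathbb R}$.

The other statements hold because $\Omega\to M_{\mathbb C}$ is locally the projection of a product, and a holomorphic function vanishing on an open piece of $M_{\mathbb R}$ is zero. ∎

## 5. The unimodular lattice

Fix $r\equiv2$ mod 8 with $r>2b+4$, and let $M$ be the even unimodular lattice of signature $(r,2)$. Put $Y=D_M/\Gamma_M$. For $m>0$, let $P(m)\subset Y$ be the image of the hyperplanes $x^\perp$ with $x\in M$ primitive and $Q(x)=m$.

The inputs for $M$ are scalar modular forms for $SL(2,\mathbb Z)$. By [Bo2], there is one with a given principal part and constant term 0 if and only if (2.1) holds for all holomorphic modular forms of weight $1+r/2$. Choose $m_0$ so that such a form is determined by its coefficients $a(1),\dots,a(m_0)$. Every $a(m)$ is then a rational combination of these.

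Together with Möbius inversion, this gives for each $m>m_0$ a unit $F_m$ with the following properties. Its input has a pole of order $m$. Outside $P(1),\dots,P(m_0)$, its divisor is a positive multiple of $P(m)$.

Let $Y_0$ be the complement of $P(1),\dots,P(m_0)$ in $Y$. The $F_m$ are regular functions on $Y_0$. Let $Y_1\subseteq Y_0$ be the Zariski open set over which $\Gamma_M/\{\pm1\}$ acts freely. We consider the closed algebraic sets
$$E=\{(y,y')\in Y_0\times Y_0: F_m(y)=F_m(y')\text{ for all }m>m_0\},$$
$$E'=\{(y,[v])\in P(TY_1): dF_m(v)=0\text{ for all }m>m_0\}.$$

Let $W\subseteq Y$ be an irreducible closed subvariety, and $\widetilde W$ an irreducible component of its preimage in $D_M$. We call $W$ *full* if $\dim W\ge2$ and $\widetilde W$ spans $M_{\mathbb C}$. The next lemma describes how the second condition can fail.

**5.1 Lemma.** *Suppose that $\dim W>0$, that $W$ lies in no Heegner divisor, and that $\widetilde W$ does not span $M_{\mathbb C}$. Then $M$ has an endomorphism $e$ such that $\mathbb Q[e]$ is a field larger than $\mathbb Q$, this field contains the adjoint $e^*$, and every point of $\widetilde W$ is an eigenvector of $e$.*

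*Proof.* Each $z\in D_M$ defines a polarized Hodge structure of K3 type on $M_{\mathbb Q}$. For very general $z\in\widetilde W$ no nonzero vector of $M$ is orthogonal to $z$, so this Hodge structure is irreducible. By Zarhin's theorems [Za], its endomorphism algebra is a field closed under adjoints, and if this field is $\mathbb Q$ then the Hodge group is $SO(M_{\mathbb Q})$.

Suppose the field is $\mathbb Q$. After passing to a torsion-free subgroup of $\Gamma_M$, we have a variation of Hodge structure over the smooth locus of a finite cover of $W$. Its connected algebraic monodromy group is normal in the generic Hodge group ([An], Theorem 1). It is nontrivial because the period map is not constant. So it equals $SO(M_{\mathbb Q})$, which acts irreducibly on $M_{\mathbb C}$. But the span of $\widetilde W$ is invariant under monodromy, a contradiction.

So the field is larger than $\mathbb Q$, and we let $e$ be a generator preserving $M$. Then $z$ is an eigenvector of $e$. As $z$ is very general and $M$ has only countably many endomorphisms, the same holds on all of $\widetilde W$. ∎

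**5.2 Proposition.**

(a) *Let $C$ be an irreducible component of $E$. If the closures in $Y$ of both its projections are full, then $C$ lies in the diagonal.*

(b) *No irreducible component of $E'$ has a projection whose closure in $Y$ is full.*

*Proof.* (a) Let $B$ be a small ball in the smooth part of the preimage of $C$ in $D_M\times D_M$. The two projections lift to full maps $z,z':B\to M_{\mathbb C}$. We form $\Omega$ using $z$.

Let $(t,x)\in\Omega$ with $x\in M$ primitive, and put $m=Q(x)$. Then $m>m_0$, because $z(t)$ lies over $Y_0$. The function $F_m(z)$ vanishes on $\Sigma(t,x)$, and therefore so does $F_m(z')$. The hyperplanes over $P(m)$ form a locally finite family. Hence there is a primitive $x'\in M$ with
$$Q(x')=Q(x),\qquad (x',z')=0\text{ on }\Sigma(t,x).\tag{5.1}$$
In particular $N_{z'}(t,x)\ne0$. By Lemma 4.2, $N_{z'}\neq0$ everywhere on $\Omega$. Let $T$ be the linear map given by Lemma 4.1(b).

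By Lemmas 4.1(a) and 4.2 there is a nonempty open cone $U\subset M_{\mathbb R}$ such that each $x\in U$ belongs to a pair $(t,x)$ with $N_z(t,x)=\mathbb Cx$. For primitive $x\in M\cap U$, the vector $T^{-1}x'$ lies in $N_z(t,x)$, so $Tx$ is proportional to $x'$. Since $U$ contains a rational projective frame, $T$ is a multiple of a rational map. We scale it to be an integral matrix with coprime entries.

Consider the vectors $x\in M\cap U$ with $Tx\not\equiv0$ mod $p$ for every prime $p$ dividing $\det T$. They are Zariski dense, and they are multiples of primitive vectors with the same property. If such an $x$ is primitive, then so is $Tx$. Hence $Tx=\pm x'$, and (5.1) gives $Q(Tx)=Q(x)$. It follows that $T$ is an isometry of $M$.

Lemma 4.1(b) now says that $z'(t)$ is proportional to $Tz(t)$. Both $z(t)$ and $z'(t)$ lie over $D_M$, so $T\in\Gamma_M$. Thus $C$ lies in the diagonal.

(b) Suppose there is such a component. As before we obtain a full map $z:B\to M_{\mathbb C}$. We also obtain a holomorphic vector $v(t)$, tangent to the cone at $z(t)$ and not proportional to $z(t)$, with $dF_m(v)=0$ for all $m>m_0$.

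Let $(t,x)\in\Omega$, where $x\in M$ is primitive and $N_z(t,x)=\mathbb Cx$. Put $m=Q(x)$. At a very general point $t_1$ of $\Sigma(t,x)$, the special lattice of $z(t_1)$ is $\mathbb Zx$. Near $z(t_1)$ we therefore have $F_m=(x,\cdot)^a h$, with $a>0$ and $h$ holomorphic and nonzero. Off $\Sigma(t,x)$ this gives
$$a\,\frac{(x,v)}{(x,z)}+\frac{dh(v)}{h}=0.$$
The second term is holomorphic, so $(x,v)$ vanishes on $\Sigma(t,x)$.

By Lemma 4.2 the function $(x,v(t))$ vanishes on all of $\Omega$. For general $t$ this says that $v(t)$ is orthogonal to $z(t)^\perp$. So $v(t)$ is proportional to $z(t)$, a contradiction. ∎

## 6. The orthogonal complement (and proof of Theorem 3.1)

We now embed $L$ in $M$. The orthogonal complement should have one short vector, up to multiples, and no symmetry. We use two published results.

The first is due to Nikulin ([Ni], Corollary 1.10.2). A positive definite even lattice of rank $c$ with a given discriminant form exists, provided $c$ is congruent mod 8 to the signature of the form and exceeds the minimal number of generators of the underlying group.

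The second is from [EMMV], §3. For any sequence of positive definite integral quadratic forms in $c\ge3$ variables, pairwise inequivalent up to scaling, the genera become equidistributed in the space of all positive definite forms modulo scaling and $GL(c,\mathbb Z)$.

**6.1 Lemma.** *Fix an integer $m\ge2$ and a number $C_0\ge m$. If $L$ has signature $(b,2)$ and $|L'/L|$ is large enough, then $L$ has a primitive embedding in $M$ whose orthogonal complement $K$ satisfies:*

1. *$K$ contains a primitive vector $v$ with $Q(v)=m$, and $Q(x)>C_0$ for all $x\in K-\mathbb Zv$;*
2. *the only isometries of $K$ are $\pm1$.*

*Proof.* Let $\mathbb Zv$ be the lattice of rank one with $Q(v)=m$. Write $q_L$ and $q_v$ for the discriminant forms of $L$ and $\mathbb Zv$. The form $(-q_L)\oplus(-q_v)$ has signature $1-b$ mod 8 and needs at most $b+3$ generators. The number $c=r-b-1$ is congruent to $1-b$ and exceeds $b+3$. So there is a genus of positive definite even lattices of rank $c$ with this discriminant form.

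The quadratic forms in this genus are primitive, since their discriminant group needs fewer than $c$ generators. Their determinant is $2m|L'/L|$. Fix a nonempty, relatively compact open set in the space of forms modulo scaling and equivalence, consisting of forms whose only isometries are $\pm1$. By equidistribution, the genus contains a lattice $K_0$ in this set once $|L'/L|$ is large. By relative compactness, the minimum of $K_0$ tends to infinity with $|L'/L|$.

Glue $\mathbb Zv$ to $K_0$ along $q_v$. The result is an even lattice $K$ with discriminant form $-q_L$. It is generated by $\mathbb Zv\oplus K_0$ and a vector $v/2m+k$, where $k\in K_0'$ has order $2m$ modulo $K_0$. Gluing $K$ to $L$ gives an even unimodular lattice of signature $(r,2)$, which we identify with $M$.

We have $K\cap\mathbb Qv=\mathbb Zv$. Every other vector of $K$ has a nonzero projection to $\frac1{2m}K_0$. This proves the first statement when $|L'/L|$ is large.

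An isometry of $K$ must now send $v$ to $\pm v$. So it preserves $K_0=v^\perp\cap K$ and acts on it by a sign. If the two signs differed, $K$ would contain both $v/2m+k$ and $-v/2m+k$, hence $v/m$. This is false because $m\ge2$. ∎

*Proof of Theorem 3.1.* We first make several choices that depend only on $M$.

Let $Z_1,\dots,Z_s$ be those subvarieties of $Y$ which are not full and which are the closure of a projection of an irreducible component of $E$ or $E'$. By Proposition 5.2:

- if $(y,y')\in E$ and $y\ne y'$, then $y$ or $y'$ lies in some $Z_i$;
- if $(y,[v])\in E'$, then $y$ lies in some $Z_i$.

By Lemma 5.1, each $Z_i$ is of one of three types:

(A) it lies in a Heegner divisor;

(B) it has dimension at most 1 and lies in no Heegner divisor;

(C) it has an endomorphism $e_i$ as in Lemma 5.1.

By Lemma 2.1 we may fix a holomorphic product $\Psi$ on $D_M$, with trivial character and positive weight $w$. Choose $m_1>m_0$ so large that:

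- $E$ and $E'$ are defined by the $F_m$ with $m\le m_1$;
- the input of $\Psi$ has a pole of order at most $m_1$;
- each $Z_i$ of type (A) lies in some $P(m)$ with $m\le m_1$.

Put $m_2=m_1+1$. The varieties of type (B) meet $P(m_2)$ in a finite set $\mathcal F$. Choose $C_0\ge m_2$ such that $C_0\ge m_2|\lambda|$ for every eigenvalue $\lambda$ of every $e_i^*e_i$.

Finally, choose $d$ so large that Lemma 6.1 applies with $m=m_2$ and this $C_0$. We also require $d$ to exceed $2^{b+2}$ and the determinants of the special lattices of the points of $\mathcal F$.

Now let $|L'/L|\ge d$, and embed $L$ in $M$ as in Lemma 6.1, with $D_L\subset D_M$. We begin with the orthogonal case. Let $z\in D_L$ be non-special, and let $y$ be its image in $Y$. The special lattice of $z$ in $M$ is exactly $K$. Since $K$ has no nonzero vector with $Q\le m_1$, we have $y\in Y_0$.

*The point $y$ lies in no $Z_i$.* It lies in no variety of type (A), again because $K$ has no nonzero vector with $Q\le m_1$. It lies on $P(m_2)$, but not in $\mathcal F$, because $\det K=|L'/L|\geq d$. This excludes type (B).

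Suppose $y$ lies in a variety of type (C). Then $z$ is an eigenvector of some $\Gamma_M$-conjugate $e$ of $e_i$, and hence also of $e^*$. So $e$ and $e^*$ preserve $K$. The operator $e^*e$ is self-adjoint on the positive definite space $K_{\mathbb R}$, which gives
$$Q(ev)=\tfrac12(v,e^*ev)\le C_0.$$
By Lemma 6.1, $ev\in\mathbb Zv$. This is impossible, since $e$ has no rational eigenvalue.

*Stabilizers.* Suppose $\gamma\in\Gamma_M$ sends $z$ to a non-special point of $D_L$. Then $\gamma K=K$. Replacing $\gamma$ by $-\gamma$ if necessary, we may assume that $\gamma$ is the identity on $K$. Since $M$ is unimodular, $\gamma$ then acts trivially on $L'/L$. So it restricts to an element of $\Gamma_L$. Conversely, every element of $\Gamma_L$ extends to $M$ by the identity on $K$.

Suppose such a $\gamma$ fixes the point $z$. It has finite order, and acts on the line $z$ by some root of unity $\zeta$. If $\zeta\ne1$, any vector of $L$ fixed by $\gamma$ is orthogonal to $z$, hence zero. Then $\gamma-1$ maps $L'$ injectively into $L$, so that
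$$|L'/L|\le|\det(\gamma-1)|\le2^{b+2}.$$
This contradicts the choice of $d$. So $\zeta=1$. Then $\gamma x-x$ is orthogonal to $z$ for all $x\in L$, and $\gamma=1$.

This proves part 1. It also shows that $y\in Y_1$, that $D_L\to Y$ is an immersion at $z$, and that $X\to Y$ is injective on non-special points.

*Restriction.* Let $f$ be the input of $\Psi$, or of some $F_m$ with $m\le m_1$. No component of the divisor of this product contains $D_L$. On $D_L$, the Siegel theta function of $M$ is the pairing of the Siegel theta function of $L$ with the vector-valued theta series $\theta_K$. Hence the product restricts to a Borcherds product for $L$, with input $f\theta_K$ (see also [Ma1]). It has the same weight and trivial character. Applied to $\Psi$, this proves part 3.

The restrictions of the $F_m$ with $m_0<m\le m_1$ are therefore units for $L$. If they agree at two non-special points, then the images $y,y'$ satisfy $(y,y')\in E$. Neither image lies in any $Z_i$, so $y=y'$, and the two points agree in $X$. Likewise $E'$ has no point over $y$. So the $dF_m$ span the cotangent space of $Y$ at $y$, and hence that of $D_L$ at $z$. This proves part 2.

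*The Hermitian case.* A non-special point of the ball $D$ is a non-special point of $D_L$, and $D$ is a submanifold of $D_L$. So everything follows by restriction, once we show that two non-special points $z,z'\in D$ which are equivalent under $\Gamma_L$ are equivalent under $\Gamma$.

Suppose $\gamma z=z'$ with $\gamma\in\Gamma_L$. Both $z$ and $z'$ lie in the same eigenspace of $\delta$, so $\gamma\delta-\delta\gamma$ annihilates $z$. The image of its adjoint is a rational subspace orthogonal to $z$, and is therefore zero. Thus $\gamma$ commutes with $\delta$, that is, $\gamma\in\Gamma$. ∎

## Literature

[AF] Allcock, D. and Freitag, E.: *Cubic surfaces and Borcherds products,* Comment. Math. Helv. **77**, 270–296 (2002)

[An] André, Y.: *Mumford–Tate groups of mixed Hodge structures and the theorem of the fixed part,* Compositio Math. **82**, 1–24 (1992)

[BB] Baily, W. L. and Borel, A.: *Compactification of arithmetic quotients of bounded symmetric domains,* Ann. of Math. **84**, 442–528 (1966)

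[Bo1] Borcherds, R.: *Automorphic forms with singularities on Grassmannians,* Invent. Math. **132**, 491–562 (1998)

[Bo2] Borcherds, R.: *The Gross–Kohnen–Zagier theorem in higher dimensions,* Duke Math. J. **97**, 219–233 (1999); correction, **105**, 183–184 (2000)

[Br1] Bruinier, J. H.: *On the converse theorem for Borcherds products,* J. Algebra **397**, 315–342 (2014)

[Br2] Bruinier, J. H.: *Borcherds products with prescribed divisor,* Bull. London Math. Soc. **49**, 979–987 (2017)

[EMMV] Einsiedler, M., Margulis, G., Mohammadi, A. and Venkatesh, A.: *Effective equidistribution and property $(\tau)$,* J. Amer. Math. Soc. **33**, 223–289 (2020)

[GPY] Gritsenko, V., Poor, C. and Yuen, D. S.: *Borcherds products everywhere,* J. Number Theory **148**, 164–195 (2015)

[HM] Howard, B. and Madapusi Pera, K.: *Arithmetic of Borcherds products,* Astérisque **421**, 187–297 (2020)

[Ho] Hofmann, E.: *Borcherds products on unitary groups,* Math. Ann. **358**, 799–832 (2014)

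[Ko] Kondō, S.: *The moduli space of Enriques surfaces and Borcherds products,* J. Algebraic Geom. **11**, 601–627 (2002)

[Ma1] Ma, S.: *Quasi-pullback of Borcherds products,* Bull. London Math. Soc. **51**, 1061–1078 (2019)

[Ma2] Ma, S.: *Borcherds products approximating Gersten complex,* arXiv:2601.13643

[Mc] McGraw, W. J.: *The rationality of vector valued modular forms associated with the Weil representation,* Math. Ann. **326**, 105–122 (2003)

[Ni] Nikulin, V. V.: *Integral symmetric bilinear forms and some of their applications,* Math. USSR Izv. **14**, 103–167 (1980)

[PSY] Poor, C., Shurman, J. and Yuen, D. S.: *Finding all Borcherds product paramodular cusp forms of a given weight and level,* arXiv:1803.11092

[RW] Rouse, J. and Webb, J. J.: *On spaces of modular forms spanned by eta-quotients,* Adv. Math. **272**, 200–224 (2015)

[Sh] Shiffman, B.: *Synthetic projective geometry and Poincaré's theorem on automorphisms of the ball,* Enseign. Math. **41**, 201–215 (1995)

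[Ya] Yao, H.: *The injectivity of the Kudla–Millson lift on unitary Shimura varieties,* arXiv:2611.21692

[Za] Zarhin, Yu. G.: *Hodge groups of K3 surfaces,* J. Reine Angew. Math. **341**, 193–220 (1983)
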